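\documentclass{amsart}

\usepackage[a4paper,hmargin=3.5cm,vmargin=4cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{enumerate}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\B{\mathbb{B}}
\def\Bcal{\mathcal{B}}
\def\Jcal{\mathcal{J}}
\def\Mcal{\mathcal{M}}
\def\Ncal{\mathcal{N}}
\def\Pcal{\mathcal{P}}
\def\ggot{\mathfrak{g}}
\def\X{\mathbf{X}}
\def\re{\operatorname{Re}}
\def\dist{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Complete bounded minimal surfaces and conformal rigidity]
{Complete bounded minimal surfaces and conformal rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

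\begin{abstract}
We prove that the open Riemann surfaces which admit a complete bounded conformal minimal immersion into $\R^n$, $n\geq 3$, form a complete analytic set. Hence no Borel criterion solves the conformal Calabi-Yau problem.

We also construct a complete bounded minimal surface in $\R^n$ which is, up to similarities, the only bounded minimal surface with its conformal structure in any Euclidean space. In particular, the answer to the problem depends on $n$.
\end{abstract}

\maketitle

\section{Introduction}

The coordinates of a conformal minimal immersion $X:\Ncal\to\R^n$ are harmonic, so any bound on $X(\Ncal)$ says something about the function theory of $\Ncal$. Let us call an open Riemann surface {\em Calabi-Yau in $\R^n$} if it admits a complete bounded conformal minimal immersion into $\R^n$. The {\em conformal Calabi-Yau problem} asks for a characterization of these surfaces; see \cite[Chapter 7]{book}.

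When only one coordinate has to be bounded, the answer is known. Alarc\'on, Fern\'andez and L\'opez \cite{afl1} showed that every non constant harmonic function is a coordinate of a complete minimal immersion into $\R^3$. They deduced that $\Ncal$ is the conformal type of a complete non flat minimal surface in a slab if and only if it carries a non constant bounded harmonic function. The first example of such a surface is due to Jorge and Xavier \cite{jx}. The same method bounds $n-2$ coordinates in $\R^n$ \cite{afl2}.

For bounded immersions there is a growing list of sufficient conditions. Nadirashvili \cite{na} proved that the disc is Calabi-Yau, and Ferrer, Mart\'in and Meeks \cite{fmm} found examples of every topological type. All bordered Riemann surfaces are Calabi-Yau \cite{af15,adfl}. So are all surfaces of finite genus with countably many ends, none of them a point \cite{af21}, and the complements of certain Cantor sets \cite{cantor}. None of these conditions depends on the dimension. One might therefore hope for a general criterion similar to the one for slabs.

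Our main theorem says that there is none. Let $\Sigma$ be the oriented surface with one end and infinite genus. Let $\Jcal$ be the Polish space of its smooth complex structures, with the topology of smooth convergence on compact sets.

\begin{quote}
{\bf Theorem I.} {\em For every $n\geq 3$, the set of all $J\in\Jcal$ such that $(\Sigma,J)$ is Calabi-Yau in $\R^n$ is complete analytic. In particular, it is not a Borel set.

The same is true if only $n-1$ coordinates of the immersion are required to be bounded.}
\end{quote}

A criterion which takes countably many limits of, and imposes countably many inequalities on, Borel functions of $J$ defines a Borel set. This covers, for instance, Wiener type series built from capacities or moduli of compact pieces of the surface. Theorem I excludes all such criteria at once. By contrast, the criterion of \cite{afl1} defines an $F_\sigma$ set (Remark \ref{rem:slab}). Thus in $\R^3$ the problem changes its nature exactly when one passes from one bounded coordinate to two.

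Behind Theorem I there is a rigidity phenomenon. The constructions quoted above are very flexible: each of them yields an infinite dimensional family of immersions of the same Riemann surface. We show that the opposite extreme also occurs. A harmonic map $Y$ is called {\em conformal} if $\partial Y\cdot\partial Y=0$, so branch points and constant maps are allowed.

\begin{quote}
{\bf Theorem II.} {\em For every $n\geq 3$ there exist an open Riemann surface $\Ncal_n$ homeomorphic to $\Sigma$ and a complete bounded conformal minimal immersion $X:\Ncal_n\to\R^n$ with the following property.

Let $K\subset\Ncal_n$ be a compact set with connected complement, and let $Y:\Ncal_n-K\to\R^m$ be a conformal harmonic map with at most one unbounded coordinate, where $m$ is arbitrary. Then $Y=AX+b$, where $b\in\R^m$ and $A$ is a multiple of a linear isometric embedding, or zero.}
\end{quote}

This disposes of several natural expectations about the problem.

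\begin{quote}
{\bf Corollary III.} {\em
\begin{enumerate}[(a)]
\item $\Ncal_n$ is Calabi-Yau in $\R^m$ if and only if $m\geq n$.
\item If a closed disc is removed from $\Ncal_n$, the resulting surface is not Calabi-Yau in any dimension.
\item There are quasiconformal deformations of $\Ncal_n$, supported in a disc and with dilatation arbitrarily close to $1$, on which every bounded conformal harmonic map is constant.
\item $\Ncal_3$ can be chosen so that it has no injective bounded conformal minimal immersion into any $\R^m$.
\end{enumerate}}
\end{quote}

So being Calabi-Yau depends on the dimension, is not a property of the ideal boundary, and is not quasiconformally invariant.

The proofs rest on one observation. A harmonic function can take different values at the two ends of a long neck, but a conformal harmonic map cannot. We attach many flat discs to a given minimal surface by long necks. Any other bounded conformal harmonic map of the new surface then induces, approximately, a map of the ambient space which is harmonic on every plane. Such a map is affine.

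The closest precedent that we know is Myrberg's surface \cite{my}, whose handles force every bounded holomorphic function to factor through a given one. The estimate on long necks is the usual argument with the Hopf differential. Opening nodes into catenoidal necks is a technique of Traizet \cite{tr}, which we combine with the period dominating sprays of Alarc\'on and Forstneri\v c \cite{af14}. The coding of analytic sets is standard \cite{ke}. For descriptive set theory applied to the conformal equivalence of Riemann surfaces, see Hjorth and Kechris \cite{hk}.

Our construction needs infinite genus. It says nothing about surfaces of finite genus with uncountably many ends, for which a criterion may still exist.

\section{Preliminaries}

Fix $n\geq 3$ and let $\B$ be the open unit ball of $\R^n$. The dot denotes the complex bilinear product, and $\nu\in\C^n$ is {\em null} if $\nu\cdot\nu=0$. A {\em bordered surface} $R$ is a compact Riemann surface, possibly disconnected, each of whose components has non empty smooth boundary. We write $R^\circ=R-\partial R$ and regard $R$ as a region in a larger Riemann surface.

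\begin{definition}
Given a Riemann surface $W$, we denote by $\Bcal_m(W)$ the set of conformal harmonic maps $Y:W\to\R^m$ with $|Y_j|\leq 1$ for $j=1,\ldots,m-1$.
\end{definition}

Conformality gives $|\partial Y_m|^2\leq\sum_{j<m}|\partial Y_j|^2$. Hence the standard properties of bounded harmonic functions carry over to $\Bcal_m$. Below, $c_m$ denotes constants depending only on $m$.

\begin{enumerate}[(B1)]
\item If $Y\in\Bcal_m(\{|z|<\rho\})$, then $|\partial Y/\partial z(0)|\leq c_m/\rho$.
\item Let $W$ be connected, and let $W_i\subset W$ be open sets such that each compact subset of $W$ lies in $W_i$ for large $i$. A sequence $Y_i\in\Bcal_m(W_i)$ which is bounded at one point has a subsequence converging on compact sets to an element of $\Bcal_m(W)$.
\item If $F\subset W$ is finite, every element of $\Bcal_m(W-F)$ extends to an element of $\Bcal_m(W)$.
\end{enumerate}

\subsection{Minimal surfaces}

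For a bordered surface $R$, let $\Mcal(R)$ be the set of conformal minimal immersions of a neighborhood of $R$ into $\R^n$. Recall that a holomorphic $\C^n$-valued $1$-form $\phi$ equals $2\partial X$ for such an immersion if and only if it is null, has no zeros and has no real periods. In that case $X=\re\int\phi$. We will use three known results.

\begin{theorem}\label{th:known}
Let $R$ be a connected bordered surface and let $X\in\Mcal(R)$ satisfy $X(R)\subset\B$.
\begin{enumerate}[(a)]
\item Let $S$ be the union of $R$ and finitely many disjoint smooth arcs in an ambient Riemann surface, meeting $R$ only at their endpoints and transversally to $\partial R$. Then $X$ can be approximated in $\mathcal{C}^1(R)$ by conformal minimal immersions of a neighborhood of $S$ into $\B$.
\item Given distinct points $\zeta_1,\ldots,\zeta_l\in\C$ and non zero null vectors $\nu_1,\ldots,\nu_l$, there is a conformal minimal immersion $H:\C\to\R^n$ with $H(\zeta_i)=0$ and $2\partial H=\nu_i\,d\zeta$ at $\zeta_i$ for all $i$.
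\item Given $x_0\in R^\circ$ and $\lambda>0$, the map $X$ can be approximated uniformly on $R$ by $X'\in\Mcal(R)$ with $\dist_{X'}(x_0,\partial R)>\lambda$.
\end{enumerate}
\end{theorem}

Item (a) is the Mergelyan theorem for conformal minimal immersions \cite[Section 5]{emb}, \cite[Theorem 3.6.1]{book}. It is applied after extending $X$ along the arcs as a generalized conformal minimal immersion with values in $\B$. Item (b) is a special case of the jet interpolation theorem of \cite{ac}. Item (c) is \cite[Lemma 4.1]{adfl}, followed by a $\mathcal{C}^1$ approximation by immersions defined near $R$ \cite[Theorem 3.1]{emb}.

\subsection{Necks}

The first lemma is the place where conformality is essential.

\begin{lemma}\label{lem:neck}
Let $0<\tau<1/4$ and $Y\in\Bcal_m(\{\tau^2<|z|<1\})$. Then the mean values of $Y$ on the circles $|z|=1/2$ and $|z|=2\tau^2$ differ by at most $c_m\tau|\log\tau|$.
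\end{lemma}

\begin{proof}
The mean of $Y$ on the circle $|z|=r$ is a constant plus $F\log r$, where $F\in\R^m$, and
\[
z\,\frac{\partial Y}{\partial z}=\frac F2+\sum_{k\neq 0}a_kz^k,\qquad a_k\in\C^m.
\]
By (B1) this function is bounded by $c_m$ on both circles. So $|a_k|\leq c_m2^k$ and $|a_{-k}|\leq c_m(2\tau^2)^k$ for $k\geq 1$. Its square is identically zero, and the constant term of the square gives
\[
\frac{|F|^2}{4}=-2\sum_{k\geq 1}a_k\cdot a_{-k}\leq 2c_m^2\sum_{k\geq 1}(4\tau^2)^k .
\]
Thus $|F|\leq c_m\tau$ with a new constant, and the lemma follows.
\end{proof}

Let $R$ be a bordered surface and $X\in\Mcal(R)$. A {\em node} of $X$ is a pair of distinct points $p,q\in R^\circ$, with conformal coordinates $z,z'$ centered at them, such that
\begin{equation}\label{eq:node}
X(p)=X(q),\qquad 2\partial X=\nu\,dz\ \text{ at }p,\qquad 2\partial X=\bar\nu\,dz'\ \text{ at }q
\end{equation}
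for some $\nu\in\C^n$. Consider finitely many nodes, made of pairwise distinct points. Condition \eqref{eq:node} is preserved when $z$ and $z'$ are multiplied by the same positive number. We may therefore assume that the closed unit coordinate discs are defined, pairwise disjoint and as small in $R$ as we like.

For $0<\tau<1/4$, let $R_\tau$ be the surface obtained by deleting the discs $|z|<\tau^2$, $|z'|<\tau^2$ of each node and identifying the remaining annuli by $zz'=\tau^2$. We call these annuli the {\em necks}. Every compact subset of $R$ which misses the nodes is a subset of $R_\tau$ for small $\tau$.

\begin{lemma}\label{lem:open}
Assume that $R$ becomes connected when the two points of each node are identified, and that $X(R)\subset\B$. Then for all small $\tau$ there is $X_\tau\in\Mcal(R_\tau)$ with $X_\tau(R_\tau)\subset\B$, such that $X_\tau\to X$ in $\mathcal{C}^1$ on compact subsets of $R$ minus the nodes as $\tau\to 0$.
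\end{lemma}

\begin{proof}
We enlarge $R$ slightly, so that it is enough to work with maps which are continuous on $R$ and holomorphic in $R^\circ$. Let $G=\C^*\cdot SO(n,\C)$ and let $\ggot$ be its Lie algebra. The group $G$ acts transitively on the non zero null vectors. If $\nu$ is such a vector, then $\ggot\nu=\{v:v\cdot\nu=0\}$. This space contains $\C\nu$ and the real vectors orthogonal to $\nu$, so $\re(\ggot\nu)=\R^n$. If $e\cdot e\neq 0$, then $\ggot e=\C^n$.

Put $\phi=2\partial X$. On the two discs of a node we can write $\phi=g(z)\nu\,dz$ and $\phi=g'(z')\bar\nu\,dz'$, where $g,g'$ are holomorphic maps into $G$ with $g(0)=g'(0)=I$. Choose $e\in\R^n$ with $e\cdot\nu=0$ and $e\cdot e=2\nu\cdot\bar\nu$. On the neck consider the catenoidal form
\[
\chi_\tau=(z\nu+\tau e-z'\bar\nu)\frac{dz}{z}=(z'\bar\nu-\tau e-z\nu)\frac{dz'}{z'} .
\]
It is null and has no zeros.

{\em Step 1: a spray.} Choose a graph $\Lambda\subset R^\circ$ which is a deformation retract of $R$ and meets each coordinate disc in the radius $[0,1]$. After identifying the two points of each node, choose a homology basis of loops $\lambda_i$ in $\Lambda$. We can do this so that each $\lambda_i$ runs once through an arc which lies outside the coordinate discs and is met by no other loop.

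Let $(p_j,q_j)$ be the nodes and $e_j$ the corresponding vectors. For continuous $h:\Lambda\to\ggot$ with $h(p_j)=h(q_j)$ for all $j$, consider the real linear map
\[
h\longmapsto\Big(\big(\re\textstyle\int_{\lambda_i}h\phi\big)_i,\ \big(\re(\sqrt{-1}\,h(p_j)e_j)\big)_j\Big).
\]
It is onto. Indeed, we first prescribe the second group of entries using $\ggot e_j=\C^n$. We then correct each entry of the first group on the corresponding arc, using $\re(\ggot\nu)=\R^n$. By Mergelyan's theorem with interpolation, there are holomorphic maps $h_1,\ldots,h_d:R\to\ggot$ with $h_k(p_j)=h_k(q_j)$ whose images form a real basis of the target. For $\xi\in\R^d$ put $\Gamma_\xi=\exp(\sum_k\xi_kh_k)$ and
\[
\Pcal_0(\xi)=\Big(\big(\re\textstyle\int_{\lambda_i}\Gamma_\xi\phi\big)_i,\ \big(\re(\sqrt{-1}\,\Gamma_\xi(p_j)e_j)\big)_j\Big).
\]
We have $\Pcal_0(0)=0$, because $X(p_j)=X(q_j)$ and $e_j$ is real. Moreover $\Pcal_0$ is a diffeomorphism near $0$. From now on $\xi$ stays in a small closed ball, and all estimates are uniform in $\xi$.

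{\em Step 2: gluing.} On the neck of a node $(p,q)$ put
\[
\psi=\Gamma_\xi(z)\,g(z)\,\Gamma_\xi(p)^{-1}\,\Gamma_\xi(z')\,g'(z')\,\chi_\tau ,
\]
where $\Gamma_\xi(z)$ and $\Gamma_\xi(z')$ are read in the discs around $p$ and $q$, respectively.

Let $D$ be the union of the closed unit coordinate discs, and let $R^e$ be $R$ minus the open discs of radius $1/2$. Put $O=D\cap R^e$, and let $N$ be the union of the necks. Then $R_\tau=R^e\cup N$ and $R^e\cap N=O$. On $O$ we have $\psi=\Gamma_\xi\phi+O(\tau)$. Hence $\psi=\exp(f)\,\Gamma_\xi\phi$ there, where $f:O\to\ggot$ is holomorphic, of size $O(\tau)$, and depends continuously on $\xi$.

The additive Cousin problem on the fixed surface $R$ provides a bounded linear operator $u\mapsto(u^e,u^D)$. It takes a holomorphic map $u:O\to\ggot$ to holomorphic maps on $R^e$ and $D$ with $u^e-u^D=u$ on $O$. Subtracting from both a global map which interpolates $u^D$ at the centers of the discs, we may assume that $u^D$ vanishes at these centers. Define $u^N=u^D(z)+u^D(z')$ on each neck. By the Schwarz lemma, $u^e-u^N=u+O(\tau^2\|u\|)$ on $O$. So the map
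\[
u\longmapsto\log\big(\exp(-u^N)\exp(u^e)\big)
\]
differs from the identity, near $u=0$ and for small $\tau$, by a map with small Lipschitz constant. The contraction principle gives $u=O(\tau)$, continuous in $\xi$, with $\exp(u^e)=\exp(u^N)\exp(f)$ on $O$. Therefore
\[
\phi_{\tau,\xi}=\exp(u^e)\,\Gamma_\xi\phi\ \text{ on }R^e,\qquad \phi_{\tau,\xi}=\exp(u^N)\,\psi\ \text{ on }N
\]
defines a null holomorphic $1$-form on $R_\tau$ without zeros.

{\em Step 3: periods.} The segments $z\in[\tau,1]$ and $z'\in[\tau,1]$ meet at the waist $|z|=\tau$ of the neck. So each $\lambda_i$ gives a loop in $R_\tau$, and these loops together with the waists generate $H_1(R_\tau,\mathbb{Z})$. On the first segment $\phi_{\tau,\xi}=\Gamma_\xi\phi+O(\tau)\,dz/z$, and likewise on the second. Thus the period along $\lambda_i$ is $\int_{\lambda_i}\Gamma_\xi\phi+O(\tau|\log\tau|)$.

On the $j$-th waist, the matrix multiplying $\chi_\tau$ is $\Gamma_\xi(p_j)+O(\tau)$, and $\chi_\tau=O(\tau)\,dz/z$. So the period along this waist is
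\[
2\pi\sqrt{-1}\,\tau\,\big(\Gamma_\xi(p_j)e_j+O(\tau)\big).
\]
Let $\Pcal_\tau(\xi)$ be the list of real parts of all these periods, those of the waists being divided by $2\pi\tau$. Then $\Pcal_\tau$ is continuous and tends uniformly to $\Pcal_0$. By degree theory it has, for small $\tau$, a zero $\xi_\tau$ with $\xi_\tau\to 0$.

Set $X_\tau=\re\int\phi_{\tau,\xi_\tau}$, normalized to agree with $X$ at a point of $R^e$. The same estimate for integrals across the necks shows that $X_\tau\to X$ away from the nodes, on every component of $R$. Finally $X_\tau(R_\tau)\subset\B$ for small $\tau$ by the maximum principle.
\end{proof}

The surface $R_\tau$ depends only on the coordinates at the nodes. Hence the lemma applies simultaneously to finitely many immersions which have the same nodes.

\section{The Rigidity Lemma}

For Theorem I we must rigidify several immersions of one surface at the same time. Given $N\geq 1$, put $V=(\R^n)^N$. We call an affine map $L:V\to\R^m$ {\em split} if
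\[
L(x^1,\ldots,x^N)=b+\sum_{s=1}^NA_sx^s,\qquad A_s^TA_{s}=\lambda_sI,\qquad A_s^TA_{s'}=0\ \text{ for }s\neq s',
\]
where $\lambda_s\geq 0$. The ranges of the $A_s$ are mutually orthogonal, so at most $m$ of them are non zero.

\begin{lemma}\label{lem:rigid}
Let $R$ be a connected bordered surface and let $\X=(X^1,\ldots,X^N)\in\Mcal(R)^N$ take values in $\B^N$. Let $C\subset R$ be a compact set not containing $\partial R$. Let $K$ and $E$ be disjoint compact subsets of $C\cap R^\circ$, possibly empty, such that $R^\circ-K$ is connected.

Then, for any $m\in\N$ and $\epsilon>0$, there exist a connected bordered surface $R'$, a map $\X'\in\Mcal(R')^N$ with values in $\B^N$, and a compact set $C'\subset (R')^\circ$, satisfying the following conditions.
\begin{enumerate}[(i)]
\item $\partial R'$ is connected and $R'$ has larger genus than $R$.
\item A neighborhood of $C$ in $R$ is conformally identified with an open subset of $R'$, boundary points going to boundary points, and $\|\X'-\X\|_{\mathcal{C}^1(C)}<\epsilon$.
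\item $K\cup E\subset(C')^\circ$, and for every $Y\in\Bcal_m((C')^\circ-K)$ there is a split map $L$ with $|Y-L\circ\X|<\epsilon$ on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W=R^\circ-K$. Choose an open ball $B\subset V$, centered at a point of $\X(R^\circ-C)$, such that the concentric closed ball $\overline{2B}$ of twice the radius lies in $\B^N$. Choose an open disc $U$ with $\overline U\subset R^\circ-C$ such that $\X|_U$ is injective and $\X(U)\subset B$.

An {\em admissible plane} is a plane in $V$ with a parametrization $\zeta\mapsto x+\re(\zeta\nu)$, $\zeta\in\C$, where $\nu=(\nu^1,\ldots,\nu^N)$ and each $\nu^s$ is a non zero null vector. The parametrization is conformal, and each of its $N$ components is a conformal minimal immersion. Call two points of $V$ {\em generic} if all $N$ components of their difference are non zero. Two generic points lie on a common admissible plane.

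We choose a countable dense set $Z\subset B$ and a sequence of admissible planes $\Pi_i$ meeting $B$, such that:
\begin{itemize}
\item $Z$ contains the image under $\X$ of a dense subset of $U$,
\item the $\Pi_i$ are dense among the admissible planes which meet $B$,
\item any two generic points of $Z$ lie on a common $\Pi_i$, and
\item $Z\cap\Pi_i$ is dense in $B\cap\Pi_i$ for every $i$.
\end{itemize}
To do so, start with countable families satisfying the density conditions on $Z$ and the first two conditions. Then add, alternately and countably often, planes through the generic pairs and countable dense subsets of the new planes. Let $\Delta_i$ be the open disc $\Pi_i\cap 2B$. We regard $W$ and the $\Delta_i$ as pairwise disjoint Riemann surfaces.

The rest of the proof consists of three claims and a final step.

\begin{claim}\label{cl:affine}
Let $Y_i\in\Bcal_m(\Delta_i)$, $i\in\N$, satisfy $Y_i=Y_{i'}$ on $Z\cap\Delta_i\cap\Delta_{i'}$ for all $i,i'$. Then there is a split map $L$ with $Y_i=L|_{\Delta_i}$ for all $i$.
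\end{claim}

\begin{proof}
The $Y_i$ define a map $\Phi:Z\to\R^m$. By (B1) they are Lipschitz on the convex sets $B\cap\Pi_i$, with a constant independent of $i$. Hence $\Phi$ satisfies a Lipschitz estimate on generic pairs. Given any $x,y\in Z$, there are points of $Z$ arbitrarily close to $y$ which are generic with respect to both. So the estimate holds on all pairs, and $\Phi$ extends continuously to $B$. The extension equals $Y_i$ on $B\cap\Pi_i$. Passing to limits, $\Phi$ is conformal and harmonic on the intersection of $B$ with every admissible plane.

The family of admissible planes is translation invariant, so the mollifications of $\Phi$ are harmonic on these planes as well. Let $\mathcal{H}$ be the Hessian of one coordinate of a mollification at some point, extended complex bilinearly. Then
\[
\mathcal{H}(\nu,\bar\nu)=0
\]
whenever all the $\nu^s$ are null; by continuity, some of them may vanish.

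Taking a single non zero component, we see that each diagonal block of $\mathcal{H}$ has trace zero on every $2$-plane of $\R^n$. Since $n\geq 3$, these blocks vanish. Taking two non zero components we get $\re\mathcal{H}_{ss'}(\nu^s,\overline{\nu^{s'}})=0$. We may multiply $\nu^s$ by $\sqrt{-1}$, and the null vectors span $\C^n$, so $\mathcal{H}_{ss'}=0$ too. Thus $\Phi$ is the restriction of an affine map $L=b+\sum A_sx^s$.

Conformality on the admissible planes means that
\[
\Big(\sum_sA_s\nu^s\Big)\cdot\Big(\sum_sA_s\nu^s\Big)=0
\]
for all null $\nu^1,\ldots,\nu^N$. With a single non zero component, this says that the quadratic form $A_s^TA_s$ vanishes on the null cone, so it is a multiple of $I$. With two, it gives $A_s^TA_{s'}=0$. So $L$ is split. Finally $Y_i=L$ on all of $\Delta_i$ by analytic continuation.
\end{proof}

We now pass to a finite configuration. Let $Z_j$ be the set of the first $j$ points of $Z$ in some enumeration. Declare two of the sets $\X(U),\Delta_1,\ldots,\Delta_j$ adjacent if they share a point of $Z_j$. Let $I_j$ be the set of indices $i\leq j$ such that $\Delta_i$ is joined to $\X(U)$ by a chain of adjacent sets. Every $i$ belongs to $I_j$ for large $j$, because a point of $Z\cap\Delta_i$ and a point of $Z\cap\X(U)$ are both generic with respect to some third point of $Z$. Put
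\[
W_j=W\sqcup\bigsqcup_{i\in I_j}\Delta_i .
\]
The {\em representatives} of $x\in Z_j$ in $W_j$ are the point of $U$ mapped to $x$ by $\X$, if there is one, and the copies of $x$ in the discs $\Delta_i$, $i\in I_j$, which contain it.

\begin{claim}\label{cl:finite}
There is $j$ with the following property. Suppose that $Y\in\Bcal_m(W_j)$ and that, for every $x\in Z_j$, the values of $Y$ at any two representatives of $x$ differ by less than $1/j$. Then $|Y-L\circ\X|<\epsilon$ on $E$ for some split map $L$.
\end{claim}

\begin{proof}
Otherwise, choose a counterexample $Y^{(j)}$ for each $j$. Adding a constant to the last coordinate, we may assume that the $Y^{(j)}$ are bounded at a point of $W$. By (B2) and the chains above, a subsequence converges on compact subsets of $W$ and of every $\Delta_i$. The limit $Y$ takes the same value at all representatives of each point of $Z$.

By Claim \ref{cl:affine}, $Y$ equals one split map $L$ on all the discs. Every point of $Z$ lies on some disc, so $Y=L\circ\X$ on a dense subset of $U$. Since $W$ is connected, $Y=L\circ\X$ on $W$. Hence $|Y^{(j)}-L\circ\X|<\epsilon$ on $E$ for some large $j$, a contradiction.
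\end{proof}

Fix this $j$. The sheets through a point of $Z_j$ are in general not tangent, so we cannot join them directly by necks. We insert an auxiliary disc instead.

Let $x\in Z_j$ have representatives $p_1,\ldots,p_l$, with $l\geq 1$. Choose a conformal coordinate $z_i$ centered at $p_i$. Let $\nu_i\,dz_i$ be the value at $p_i$ of twice the $(1,0)$-derivative of the given map into $V$; this map is $\X$ on $W$ and the inclusion on the discs. Applying Theorem \ref{th:known}(b) to each of the $N$ components, we get $\mathbf{H}:\C\to V$ with
\[
\mathbf{H}(i)=0,\qquad 2\partial\mathbf{H}=\bar\nu_i\,d\zeta\ \text{ at }\zeta=i,\qquad i=1,\ldots,l.
\]
By (B1) we can choose $\rho>l$ so large that
\begin{equation}\label{eq:hub}
|Y(i)-Y(i')|<1/j\quad\text{for all }Y\in\Bcal_m(\{|\zeta|<\rho\})\text{ and }1\leq i,i'\leq l .
\end{equation}
The {\em hub} of $x$ is the disc $\{|\zeta|\leq\rho\}$ with the map $x+\kappa\mathbf{H}$, where $\kappa>0$ is so small that the image lies in $2B$. The point $p_i$ and the point $\zeta=i$ of the hub, with the coordinates $z_i$ and $z_i'=\kappa(\zeta-i)$, form a node of all $N$ components.

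Let $S$ be the disjoint union of $R$, the closed discs $\overline\Delta_i$ with $i\in I_j$, and the hubs. We take the coordinate discs of the nodes in $R$ inside $U$. By the definition of $I_j$, identifying the two points of each node makes $S$ connected. Let $S_\tau$ be the surface with opened nodes. Let $C_\tau\subset S_\tau$ be the complement of the open $\tau$-neighborhood of the boundary, measured in a fixed metric on $S$. For small $\tau$ the set $C_\tau^\circ$ contains $K\cup E$ and all the necks.

\begin{claim}\label{cl:necks}
If $\tau$ is small enough, then for every $Y\in\Bcal_m(C_\tau^\circ-K)$ there is a split map $L$ with $|Y-L\circ\X|<\epsilon$ on $E$.
\end{claim}

\begin{proof}
Otherwise there are counterexamples $Y_\tau$ for a sequence $\tau\to 0$. We may assume that they are bounded at a point of $W$. By Lemma \ref{lem:neck}, the mean values of $Y_\tau$ on the circles $|z|=1/2$ and $|z'|=1/2$ of each node differ by $o(1)$.

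Using (B2) on one component after another, we get a subsequence which converges on compact subsets of $S^\circ-K$ minus the nodes. By (B3), the limit extends to $Y\in\Bcal_m(S^\circ-K)$. By the mean value property, $Y$ takes the same value at the two points of each node.

Now \eqref{eq:hub} shows that $Y|_{W_j}$ satisfies the hypothesis of Claim \ref{cl:finite}. So $|Y-L\circ\X|<\epsilon$ on $E$ for some split $L$. The convergence is uniform on $E$, so the same inequality holds for $Y_\tau$ when $\tau$ is small, a contradiction.
\end{proof}

To finish, fix $\tau$ so small that Claim \ref{cl:necks} holds and that Lemma \ref{lem:open} gives $\X_\tau\in\Mcal(S_\tau)^N$, with values in $\B^N$ and $\|\X_\tau-\X\|_{\mathcal{C}^1(C)}<\epsilon/2$. Attach to $S_\tau$ finitely many conformal bands, with feet in $\partial S_\tau-C$, so that the result has connected boundary and larger genus than $R$. Apply Theorem \ref{th:known}(a) to each component of $\X_\tau$ and to the central arcs of the bands, with error less than $\epsilon/2$ in total. This gives $\X'$.

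Let $R'$ be the union of $S_\tau$ and sufficiently thin bands along these arcs, with the corners smoothed, and put $C'=C_\tau$. Conditions (i) and (ii) are clear, and (iii) is Claim \ref{cl:necks}.
\end{proof}

\section{Main Results}

All the results of the introduction follow from one construction. It produces a Riemann surface whose bounded minimal immersions are known explicitly, and lets us decide which of them are complete.

Let $\mathcal{A}$ be one of the alphabets $\{0\}$ and $\{0,1\}$. For $\sigma\in\mathcal{A}^\N$ we write $\sigma|k$ for its initial word of length $k$. For a non empty word $s$ we write $s^-$ for $s$ without its last letter. A {\em marking} is an arbitrary set of non empty finite words, which are then called {\em marked}.

\begin{theorem}\label{th:family}
For every marking there exist an open Riemann surface $\Ncal$, a divergent path $\gamma$ in $\Ncal$, and conformal minimal immersions $X_\sigma:\Ncal\to\B$, $\sigma\in\mathcal{A}^\N$, with the following properties.
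\begin{enumerate}[(a)]
\item If $\sigma|k$ is marked for infinitely many $k$, then $X_\sigma$ is complete.
\item Otherwise $X_\sigma\circ\gamma$ has finite length.
\item Let $K\subset\Ncal$ be compact with connected complement, and let $Y:\Ncal-K\to\R^m$ be a conformal harmonic map with at most one unbounded coordinate. Then
\[
Y=b+\sum_{i=1}^mA_iX_{\sigma_i},\qquad A_i^TA_i=\lambda_iI,\qquad A_i^TA_{i'}=0\ \text{ for }i\neq i',
\]
for some $\sigma_i\in\mathcal{A}^\N$, $\lambda_i\geq 0$ and $b\in\R^m$.
\item $\Ncal$ is exhausted by connected bordered surfaces $C_0\subset C_1^\circ\subset C_1\subset\cdots$, with connected boundaries and strictly increasing genus, where $C_0$ is a disc. The Riemann surfaces $C_0\subset\cdots\subset C_k$ depend only on the marked words of length at most $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix pairs of integers $(j_k,m_k)$, $k\geq 1$, with $0\leq j_k<k$ and $m_k\geq 1$, such that every pair $(j,m)$ with $j\geq 0$, $m\geq 1$ occurs infinitely often.

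Let $R_0$ be the closed unit disc and $C_0$ a smaller concentric disc. Let $\gamma:[0,1]\to R_0$ be the radius $\gamma(t)=t$. For the empty word, take any $X_\emptyset\in\Mcal(R_0)$ with values in $\B$.

We construct recursively connected bordered surfaces $R_k$ with connected boundary, subsurfaces $C_k$ obtained from $R_k$ by deleting a thin boundary collar, and immersions $X_s\in\Mcal(R_k)$ into $\B$, one for each word $s$ of length $k$. The path $\gamma$ will lie in every $R_k$ and meet $\partial R_k$ exactly at $\gamma(1)$. We will also have
\begin{equation}\label{eq:dist}
\dist_{X_s}(\gamma(0),\partial C_k)>k\quad\text{for every marked word $s$ of length $k$}.
\end{equation}
The $\mathcal{C}^1$ norms on $R_{k+1}$ are taken with a metric which agrees with the previous one on $C_k\cup\gamma$.

Assume that the objects of index $k$ are given. Choose $\epsilon_k>0$, with $\epsilon_0<1$ and $\epsilon_k<\epsilon_{k-1}/2$ for $k\geq 1$. Take it so small that, for each word $s$ of length $k$, every map within $2\epsilon_k$ of $X_s$ in $\mathcal{C}^1(C_k)$ is an immersion into $\B$, and satisfies \eqref{eq:dist} if $s$ is marked.

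Apply Lemma \ref{lem:rigid} to $R_k$ and the tuple $\X_k=(X_s)_{|s|=k}$, with
\[
C=C_k\cup\gamma,\qquad K=C_{j_k},\qquad E=C_k-C_{j_k+1}^\circ,\qquad m=m_k,\qquad \epsilon=\epsilon_k/2 .
\]
For $k=0$ take $K=E=\emptyset$ and $m=1$ instead. The set $R_k^\circ-C_{j_k}$ is connected because $\partial C_{j_k}$ is. We obtain a surface $R_{k+1}$, immersions $X'_s$ of it, and a compact set $C'$.

Let $s$ be a word of length $k+1$. If $s$ is not marked, put $X_s=X'_{s^-}$. If $s$ is marked, use Theorem \ref{th:known}(c) to choose $X_s\in\Mcal(R_{k+1})$, with values in $\B$ and uniformly close to $X'_{s^-}$, such that $\dist_{X_s}(\gamma(0),\partial R_{k+1})>k+1$. Since $C_k\subset R_{k+1}^\circ$ and the maps are harmonic, uniform closeness on $R_{k+1}$ gives $\mathcal{C}^1$ closeness on $C_k$. So we can arrange that
\begin{equation}\label{eq:close}
\|X_s-X_{s^-}\|_{\mathcal{C}^1(C_k)}<\epsilon_k\ \text{ for all }s,\qquad
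\|X_s-X_{s^-}\|_{\mathcal{C}^1(\gamma)}<\epsilon_k\ \text{ for unmarked }s .
\end{equation}
Finally, choose $C_{k+1}$ so large that \eqref{eq:dist} holds for $k+1$ and that its interior contains $C_k$, $C'$ and $\gamma([0,1-2^{-k}])$. This completes the recursion.

Put $\Ncal=\bigcup_kC_k$. We make the choices at step $k$ once and for all for each of the finitely many markings of the words of length at most $k$. Then (d) holds.

By \eqref{eq:close}, the limit $X_\sigma=\lim_kX_{\sigma|k}$ exists and is within $2\epsilon_k$ of $X_{\sigma|k}$ in $\mathcal{C}^1(C_k)$. Hence $X_\sigma$ is a conformal minimal immersion into $\B$. It depends continuously on $\sigma$ in the topology of $\mathcal{C}^1$ convergence on compact sets. Property (a) follows from \eqref{eq:dist}.

The path $\gamma|_{[0,1)}$ lies in $\Ncal$. It is divergent, since each $C_k$ is a compact subset of $R_k^\circ$ and $\gamma(1)\in\partial R_k$. If $\sigma|k$ is unmarked for all large $k$, then the lengths of $X_{\sigma|k}\circ\gamma$ are bounded by \eqref{eq:close}. This proves (b).

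It remains to prove (c). Choose $j$ with $K\subset C_j$. After permuting the coordinates and rescaling, we may assume that $Y\in\Bcal_m(\Ncal-C_j)$. For each of the infinitely many $k$ with $(j_k,m_k)=(j,m)$, Lemma \ref{lem:rigid}(iii) provides a split map $L_k$ with
\[
|Y-L_k\circ\X_k|<\epsilon_k\quad\text{on }C_k-C_{j+1}^\circ .
\]
At most $m$ blocks of $L_k$ are non zero. Adding zero terms if necessary, we can write
\[
L_k\circ\X_k=b_k+\sum_{i=1}^mA_{k,i}\,X_{\sigma_{k,i}|k},\qquad A_{k,i}^TA_{k,i'}=\lambda_{k,i}\,\delta_{ii'}\,I,\qquad \sigma_{k,i}\in\mathcal{A}^\N .
\]
These harmonic maps converge to $Y$, together with their derivatives, on compact subsets of $\Ncal-C_{j+1}$. At any point $x$ of this set,
\[
\sum_{i=1}^m\lambda_{k,i}\,\big|dX_{\sigma_{k,i}|k}(x)\big|^2\longrightarrow|dY(x)|^2 .
\]
Since $\mathcal{A}^\N$ is compact, $|dX_\sigma(x)|$ has a positive lower bound independent of $\sigma$. So does $|dX_{\sigma|k}(x)|$ for large $k$. Therefore the $\lambda_{k,i}$ are bounded, and then so are the $A_{k,i}$ and the $b_k$.

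Along a subsequence, $A_{k,i}\to A_i$, $b_k\to b$ and $\sigma_{k,i}\to\sigma_i$. Then $X_{\sigma_{k,i}|k}\to X_{\sigma_i}$ on compact sets, and we obtain the formula in (c) on $\Ncal-C_{j+1}$. It extends to the connected set $\Ncal-K$ by analytic continuation.
\end{proof}

By (d) and the classification of surfaces, $\Ncal$ is diffeomorphic to $\Sigma$.

The next theorem is a precise form of Theorem I. Recall that a subset of a Polish space is {\em analytic} if it is the projection of a Borel set. An analytic set is {\em complete} if every analytic subset of the Cantor set $\{0,1\}^\N$ is its preimage under some continuous map. Complete analytic sets are not Borel \cite[Sections 14 and 26]{ke}.

\begin{theorem}\label{th:borel}
Let $T\subset\{0,1\}^\N$ be an analytic set. Then there is a continuous map $t\mapsto J_t$ from $\{0,1\}^\N$ to $\Jcal$ such that:
\begin{enumerate}[(a)]
\item If $t\in T$, then $(\Sigma,J_t)$ is Calabi-Yau in $\R^3$.
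\item If $t\notin T$, then $(\Sigma,J_t)$ has no complete conformal minimal immersion with at most one unbounded coordinate into any $\R^m$.
\end{enumerate}
\end{theorem}

\begin{proof}
The set $T$ is the projection to the first factor of a $G_\delta$ subset $\bigcap_{l\geq 0}U_l$ of $\{0,1\}^\N\times\{0,1\}^\N$ \cite[14.3]{ke}. We may assume that the open sets $U_l$ decrease and that $U_0$ is the whole space. Write $[s]$ for the set of sequences beginning with the word $s$. For $t\in\{0,1\}^\N$ and a word $s$ of length $k$, put
\[
\ell(t,s)=\max\{\,l\leq k:\ [t|k]\times[s]\subset U_l\,\}.
\]
Mark $s$ when $\ell(t,s)>\ell(t,s^-)$. The sequence $\ell(t,\sigma|k)$ is non decreasing in $k$, and it is unbounded exactly when $(t,\sigma)\in\bigcap_lU_l$. Thus $t\in T$ if and only if some $\sigma$ has infinitely many marked initial words.

Let $\Ncal_t$ be the surface given by Theorem \ref{th:family} for this marking, with $n=3$ and $\mathcal{A}=\{0,1\}$. If $t\in T$, one of the $X_\sigma$ is complete, which gives (a). If $t\notin T$, then $X_\sigma\circ\gamma$ has finite length for every $\sigma$. By Theorem \ref{th:family}(c) with $K=\emptyset$, so does $Y\circ\gamma$ for every conformal harmonic map $Y$ with at most one unbounded coordinate. This gives (b).

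It remains to identify $\Ncal_t$ with $\Sigma$ in a continuous way. Exhaust $\Sigma$ by compact surfaces $\Sigma_g$, $g\geq 0$, of genus $g$ and with connected boundary. The marked words of length at most $k$ depend only on $t|k$. By Theorem \ref{th:family}(d), so do $C_k$ and its genus $g_k\geq k$. Choose recursively orientation preserving diffeomorphisms $C_k\to\Sigma_{g_k}$, each extending the previous one and depending only on $t|k$. They carry the complex structure of $\Ncal_t$ to some $J_t\in\Jcal$. The restriction of $J_t$ to $\Sigma_k$ depends only on $t|k$, so $t\mapsto J_t$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem I]
Consider the pairs $(J,X)\in\Jcal\times\mathcal{C}^\infty(\Sigma,\R^n)$. Being conformal and harmonic is a closed condition on the pair. Being an immersion and being complete are $G_\delta$ conditions. Having $n$, or $n-1$, bounded coordinates is an $F_\sigma$ condition. So both sets in Theorem I are analytic.

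A surface which is Calabi-Yau in $\R^3$ is Calabi-Yau in $\R^n$. Hence, by Theorem \ref{th:borel}, the preimage of either set under $t\mapsto J_t$ is exactly $T$. Since $T$ is arbitrary, both sets are complete.
\end{proof}

\begin{remark}\label{rem:slab}
The set of $J\in\Jcal$ which carry a non constant bounded harmonic function is $F_\sigma$. Indeed, fix $x,y\in\Sigma$ and $\delta>0$. By elliptic estimates, the set of $J$ admitting a harmonic function $u$ with $|u|\leq 1$ and $u(x)-u(y)\geq\delta$ is closed. Countably many triples $(x,y,\delta)$ suffice.

By \cite{afl1,afl2}, each such $(\Sigma,J)$ has a complete conformal minimal immersion into $\R^n$ with $n-2$ non constant bounded coordinates. So the number $n-1$ in Theorem I is where the transition takes place.
\end{remark}

\begin{proof}[Proof of Theorem II]
Apply Theorem \ref{th:family} with $\mathcal{A}=\{0\}$ and all words marked. There is a single immersion $X=X_\sigma$, and it is complete and bounded. By item (c), $Y=AX+b$ with $A=\sum_iA_i$, and $A^TA=(\sum_i\lambda_i)I$.
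\end{proof}

\begin{proof}[Proof of Corollary III]
(a) If $m\geq n$, compose $X$ with the inclusion $\R^n\subset\R^m$. If $m<n$, then $A=0$ in Theorem II, so every bounded conformal harmonic map into $\R^m$ is constant.

(b) Let $K$ be a closed disc. By Theorem II, any bounded conformal minimal immersion of $\Ncal_n-K$ extends smoothly across $K$. So it is not complete.

(c) Choose a small disc on which a coordinate of $X$ is the real part of a conformal coordinate $z$. After a translation we may assume that $X_1=\re z$ on a neighborhood of $\{|z|\leq 2r\}$. For $0<\eta<1$, let $\Ncal'$ be the surface obtained by using on this disc the chart
\[
w=z+\eta\bar z\ \text{ for }|z|\leq r,\qquad w=z+\eta r^2/z\ \text{ for }|z|\geq r .
\]
The identity $\Ncal_n\to\Ncal'$ is quasiconformal with dilatation $(1+\eta)/(1-\eta)$, and it is conformal outside $K=\{|z|\leq r\}$.

Suppose that $Y$ is a non constant bounded conformal harmonic map on $\Ncal'$. By Theorem II, $Y=AX+b$ outside $K$, with $A$ injective. Hence $X_1$ extends from the complement of $K$ to a harmonic function on $\Ncal'$. It follows that $z$ extends from $\{r<|z|\leq 2r\}$ to a holomorphic function of $w$ on the whole disc. This contradicts Cauchy's theorem, since
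\[
\int_{|z|=2r}z\,dw=-2\pi\sqrt{-1}\,\eta r^2\neq 0 .
\]

(d) In the proof of Theorem \ref{th:family}, take as $X_\emptyset$ a rescaled piece of Enneper's surface with a transverse self-intersection in $C_0^\circ$, and take $\epsilon_0$ small. Then $X$ is not injective, and by Theorem II neither is any bounded conformal minimal immersion of $\Ncal_3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ac} A. Alarc\'on and I. Castro-Infantes, {\em Interpolation by conformal minimal surfaces and directed holomorphic curves}. Anal. PDE {\bf 12} (2019), 561--604.

\bibitem{adfl} A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c and F.J. L\'opez, {\em Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves}. Proc. Lond. Math. Soc. {\bf 111} (2015), 851--886.

\bibitem{afl1} A. Alarc\'on, I. Fern\'andez and F.J. L\'opez, {\em Complete minimal surfaces and harmonic functions}. Comment. Math. Helv. {\bf 87} (2012), 891--904.

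\bibitem{afl2} A. Alarc\'on, I. Fern\'andez and F.J. L\'opez, {\em Harmonic mappings and conformal minimal immersions of Riemann surfaces into $\R^N$}. Calc. Var. Partial Differential Equations {\bf 47} (2013), 227--242.

\bibitem{af14} A. Alarc\'on and F. Forstneri\v c, {\em Null curves and directed immersions of open Riemann surfaces}. Invent. Math. {\bf 196} (2014), 733--771.

\bibitem{af15} A. Alarc\'on and F. Forstneri\v c, {\em The Calabi-Yau problem, null curves, and Bryant surfaces}. Math. Ann. {\bf 363} (2015), 913--951.

\bibitem{af21} A. Alarc\'on and F. Forstneri\v c, {\em The Calabi-Yau problem for Riemann surfaces with finite genus and countably many ends}. Rev. Mat. Iberoam. {\bf 37} (2021), 1399--1412.

\bibitem{emb} A. Alarc\'on, F. Forstneri\v c and F.J. L\'opez, {\em Embedded minimal surfaces in $\R^n$}. Math. Z. {\bf 283} (2016), 1--24.

\bibitem{book} A. Alarc\'on, F. Forstneri\v c and F.J. L\'opez, {\em Minimal surfaces from a complex analytic viewpoint}. Springer Monographs in Mathematics, Springer, 2021.

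\bibitem{fmm} L. Ferrer, F. Mart\'in and W.H. Meeks III, {\em Existence of proper minimal surfaces of arbitrary topological type}. Adv. Math. {\bf 231} (2012), 378--413.

\bibitem{cantor} F. Forstneri\v c, {\em The Calabi-Yau problem for minimal surfaces with Cantor ends}. Rev. Mat. Iberoam. {\bf 39} (2023).

\bibitem{hk} G. Hjorth and A.S. Kechris, {\em The complexity of the classification of Riemann surfaces and complex manifolds}. Illinois J. Math. {\bf 44} (2000), 104--137.

\bibitem{jx} L.P.M. Jorge and F. Xavier, {\em A complete minimal surface in $\R^3$ between two parallel planes}. Ann. of Math. {\bf 112} (1980), 203--206.

\bibitem{ke} A.S. Kechris, {\em Classical descriptive set theory}. Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{my} P.J. Myrberg, {\em \"Uber die analytische Fortsetzung von beschr\"ankten Funktionen}. Ann. Acad. Sci. Fenn. Ser. A I {\bf 58} (1949).

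\bibitem{na} N. Nadirashvili, {\em Hadamard's and Calabi-Yau's conjectures on negatively curved and minimal surfaces}. Invent. Math. {\bf 126} (1996), 457--465.

\bibitem{tr} M. Traizet, {\em An embedded minimal surface with no symmetries}. J. Differential Geom. {\bf 60} (2002), 103--153.

\end{thebibliography}

\end{document}
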